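\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\LocSys}{LocSys}
\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Oblv}{Oblv}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\rep}{\text{-rep}}
\newcommand{\modd}{\text{-mod}}
\newcommand{\Io}{\mathring{I}_1}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
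\newcommand{\ft}{\mathfrak{t}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A counterexample to tempered\\ local geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The de Rham local geometric Langlands conjecture is expected to identify the $G((t))$-categories generated by their Whittaker models with module categories over $\QCoh(\LocSys_{\check G})$. We prove that, for every nonabelian reductive group $G$, no such equivalence is compatible with geometric Satake. The counterexample is compactly generated and has depth zero. We also show that three natural definitions of the tempered part of a category give three different answers for the regular representation. As a further application, we answer a question of Yang about categories generated by invariants for a compact open subgroup.
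\end{abstract}

\tableofcontents

\section{Introduction}

The local Langlands correspondence is at its simplest on generic representations. These should be determined by their Galois parameters with no additional data, and each of them can be rebuilt from its Whittaker model. The local geometric Langlands program contains a version of this principle in families. The purpose of this paper is to show that this version is false.

Let $G$ be a reductive group in characteristic $0$, and let $\LocSys$ be the stack of de Rham $\check G$-local systems on the formal punctured disk. Frenkel and Gaitsgory \cite{FG} proposed that dg-categories with an action of $G((t))$ should correspond to dg-categories over $\LocSys$. As in the global theory \cite{AG}, the proposal needs a correction because some representations, such as the trivial one, have no Whittaker model. It is expected to hold literally for \emph{tempered} categories; see \cite[\S 1]{Ras15}, \cite{Ari} and \cite[\S 6]{Dhi}. We write $C^{\temp}$ for the subcategory of $C$ generated under the action by the Whittaker model $\Whit(C)$, which appears in this role in \cite[\S 1]{Ras20}. We call $C$ tempered if $C^{\temp}=C$. The expectation is then an equivalence
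\begin{equation}\label{expected}
G((t))\rep^{\temp}\cong\QCoh(\LocSys)\modd.
\end{equation}
It should take a category to its Whittaker model. At the very least, it should be compatible with geometric Satake: the tempered part of $D(\Gr)$ should go to the module $\Rep(\check G)$ supported at the trivial local system.

Yang's categorical Moy-Prasad theory \cite{Yang} suggests a route to such a statement. It rests on a lemma of Ben-Zvi, Gunningham and Orem \cite{BGO}: if $K$ is a Moy-Prasad subgroup, the subcategory generated by $C^K$ can be rebuilt from $C^K$ by tensoring over the Hecke category. Yang also identifies the Whittaker model in each bounded depth with invariants for a compact open subgroup and a character. He asks whether the lemma holds for every compact open subgroup \cite[Remark 2.3]{Yang}. Its Whittaker analogue would say that the natural functor
\begin{equation}\label{counit}
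\epsilon_C:\Whit\otimes_{\cB}\Whit(C)\longrightarrow C
\end{equation}
is fully faithful. Here $\Whit$ is the category of Whittaker sheaves on $G((t))$ and $\cB$ is the bi-Whittaker category. This would reduce \eqref{expected} to the expected equivalence $\cB\cong\QCoh(\LocSys)$; compare the introduction of \cite{CFGY}. In the tame Betti setting, Dhillon and Taylor \cite{DT} prove that the Iwahori-Whittaker module is properly dualizable, which is the hypothesis needed in \cite{BGO}.

Our main result, Corollary \ref{noequivalence}, says that \emph{for every nonabelian $G$, there is no equivalence \eqref{expected} compatible with geometric Satake}. This remains true if $\QCoh(\LocSys)$ is replaced by any other monoidal category. The reason is Theorem \ref{main}: there is a compactly generated category of depth $0$ which is generated by its Whittaker model, but which cannot be presented as a colimit of copies of $\Whit$.

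Changing the definition of temperedness does not restore the expected picture. Let $C^{\at}$ be the largest subrepresentation with trivial Whittaker model. The three natural candidates for the tempered part of $C$ are related by functors
\begin{equation}\label{three}
\Whit\otimes_{\cB}\Whit(C)\longrightarrow C^{\temp}\longrightarrow C/C^{\at},
\end{equation}
and all three have the same Whittaker model. We prove that \emph{for $C=D(G((t)))$, neither functor is fully faithful} (Theorems \ref{regular} and \ref{orthogonality}).

Section 2 sets up the definitions. In Section 3 we find an obstruction to presenting a category by Whittaker sheaves. We construct a natural operator $u$ on $D(\Gr)$ which vanishes on the Whittaker model. We then prove that in any category with such a presentation, $u$ satisfies a \emph{uniform} nilpotence condition.

In Section 4 we violate this condition. We use D-modules on the affine flag variety twisted by a weight $2s\rho$, where $s$ is a variable. For transcendental $s$, every such D-module is tempered. At each positive integer $s=n$ we place a tempered object, chosen so that the order of nilpotence of $u$ tends to infinity with $n$. Their product is tempered, but the nilpotence is not uniform. On the spectral side, this corresponds to the line of connections $d+2s\rho\,dt/t$, which returns to the trivial local system at every integer $s$. Raskin observed that such resonances prevent $\LocSys$ from being locally of finite type \cite[\S 1]{Ras15}.

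Section 5 treats the second functor in \eqref{three}, and gives a negative answer to Yang's question.

Several of the ideas have antecedents. Bounding the length of a construction by maps that vanish on the building blocks is the method of ghosts \cite{Chr}. The role of non-continuous functors in reconstruction problems for module categories was brought out by Gaitsgory \cite{Gai}. The link between anti-temperedness and objects in degree $-\infty$, used in Section 5, appears in work of Beraldo \cite{Ber} and of F{\ae}rgeman and Raskin \cite{FR}.

\subsection{Notation}

We work over an algebraically closed field $k$ of characteristic $0$. Throughout, $G$ is a connected reductive group which is \emph{not a torus}. We fix opposite Borel subgroups $B$ and $B^-$ with common Cartan $T$. We write $N$ for the unipotent radical of $B$ and $W$ for the Weyl group. The half-sums of positive roots and coroots are $\rho$ and $\check\rho$. The standard Iwahori subgroup is $I\subset G[[t]]$, with prounipotent radical $I^+$. We put $\Gr=G((t))/G[[t]]$ and $\Fl=G((t))/I$.

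Our conventions on categories and D-modules are those of \cite{Yang}. Dg-categories are presentable, and functors are continuous unless we say otherwise. We write $G((t))\rep$ for the category of $G((t))$-categories, enriched in dg-categories. A \emph{subrepresentation} is a full dg-subcategory closed under colimits and under the action. A category has \emph{depth $0$} if $C=C_{\leq 0}$ in the sense of \cite[Definition 2.5]{Yang}. This holds if $C$ is generated under the action by $I^+$-invariant objects. It passes to subrepresentations and to targets of equivariant functors with generating image \cite[Lemma 2.11]{Yang}.

We use untwisted D-modules on $G((t))$. The critical twist is integral, so actions at critical level are equivalent to untwisted ones \cite[\S 1]{Ras20}, and our results hold there as well.

\section{Definitions}

\subsection{Whittaker models}

Let $\psi$ be the nondegenerate character of $N((t))$ from \cite[\S 5.1]{Yang}, and put $\Whit=D(G((t)))_{N((t)),\psi}$. For a $G((t))$-category $C$, the category
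\[
\Whit(C)=\Hom_{G((t))}(\Whit,C)
\]
is the full subcategory of $(N((t)),\psi)$-invariant objects of $C$. Raskin proved that Whittaker invariants agree with coinvariants \cite[Theorem 2.1.1]{Ras21}. So $\Whit$ agrees with the category of the same name in \cite{Yang}. Moreover, $C\mapsto\Whit(C)$ is given by tensoring with a right $D(G((t)))$-module, so it commutes with colimits and tensor products.

Let $P_{\check\rho}=\operatorname{Ad}_{t^{-\check\rho}}G[[t]]$. This is a parahoric subgroup with reductive quotient $G$. Let $\Io\subset P_{\check\rho}$ be the preimage of $N$. The character $\psi$ induces a character of $\Io$, inflated from a nondegenerate character of $N$.

\begin{lemma}\label{baby}
For $C$ of depth $0$, there is an equivalence $\Whit(C)\cong C^{\Io,\psi}$, natural in $C$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.3]{Yang}, we have $\Whit_{\leq0}\cong D(G((t)))^{\Io,\psi}$. The inclusion $\Whit_{\leq0}\to\Whit$ has a continuous equivariant right adjoint \cite[Corollary 2.8]{Yang}. It therefore stays fully faithful after tensoring with $C$ over $G((t))$. Its quotient has no depth $0$ part, so the quotient is killed by tensoring with $C$ \cite[Lemma 2.9]{Yang}. Here we pass between left and right modules by inversion, which only inverts the character.
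\end{proof}

\subsection{Tempered categories}

\begin{definition}
The tempered part $C^{\temp}$ is the smallest subrepresentation of $C$ containing $\Whit(C)$. Its objects are called tempered. The category $C$ is tempered if $C^{\temp}=C$.
\end{definition}

\begin{lemma}\label{formal}
\begin{enumerate}
\item Equivariant functors preserve tempered objects. Tempered categories are closed under colimits and under tensoring with dg-categories.
\item If an equivariant functor $C\to C'$ kills $\Whit(C)$, then its image generates a subrepresentation with trivial Whittaker model. In particular, every $C$ has a largest subrepresentation $C^{\at}$ with trivial Whittaker model.
\item If $C$ has depth $0$, then $C^{\temp}$ is the subrepresentation generated by $C^{\Io,\psi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of $C'^{\temp}$ under an equivariant functor $C\to C'$ is a subrepresentation containing $\Whit(C)$. This gives the first claim of (1). The second follows because a colimit is generated by the images of its terms, and $C\otimes X$ is generated by the images of the functors $-\boxtimes x$.

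A functor has generating image exactly when its quotient is trivial, and $\Whit(-)$ preserves quotients. This gives (2). For (3), every subrepresentation of $C$ has depth $0$. By Lemma \ref{baby}, it contains $\Whit(C)$ if and only if it contains $C^{\Io,\psi}$.
\end{proof}

Put $\cB=\End_{G((t))}(\Whit)$. The functor $\epsilon_C$ of \eqref{counit} is evaluation. Its source is tempered, and it induces an equivalence on Whittaker models. So if $\epsilon_C$ is fully faithful, its essential image is $C^{\temp}$.

\subsection{The affine Grassmannian}

The category $\Sph=D(\Gr)^{G[[t]]}$ acts on $D(\Gr)$ by right convolution, commuting with $G((t))$. Its unit $\delta$ generates $D(\Gr)$ under the action of $G((t))$. Cohomological degrees refer to the perverse t-structure unless we say otherwise. An object of $\Sph$ is \emph{coherent} if it is a finite extension of shifts of the simple objects $\IC_\lambda$. We use three standard facts.

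\begin{itemize}
\item[(G1)] Convolution in $\Sph$ is t-exact \cite{MV}.
\item[(G2)] A coherent object $\cS$ is dualizable. Its dual $\cS^\vee$ is given by Verdier duality and inversion \cite[Proposition 22.10.1]{FG}. In particular, duality reverses cohomological degrees.
\item[(G3)] Put $\cW=D(\Gr)^{\Io,\psi}$ and $\cF_0=\Av_!^{\Io,\psi}\delta$, a bounded holonomic complex. The functor $\cF_0\star-:\Sph\to\cW$ is left adjoint to $\Av_*^{G[[t]]}$. There is an equivalence $\cW\cong\Rep(\check G)$ taking $\cF_0\star\IC_\lambda$ to the irreducible representation $V_\lambda$.
\end{itemize}

The last is the geometric Casselman-Shalika formula \cite{FGV}, in its Iwahori-Whittaker form \cite{ABBGM}. Here $\Rep(\check G)$ denotes the derived category, which is a direct sum of copies of $\Vect$.

\begin{definition}
A $G((t))$-category $M$ is normalized if there is an equivalence
\[
\Hom_{G((t))}(M,D(\Gr))\cong\Rep(\check G)
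\]
under which right convolution with every $\IC_\lambda$ is t-exact. A $G((t))$-category is presented by $M$ if it is a colimit in $G((t))\rep$ of categories $M\otimes X_i$, where the $X_i$ are dg-categories with the trivial action.
\end{definition}

The category $\Whit$ is normalized, by (G1), (G3) and Lemma \ref{baby}. If a monoidal category $A$ acts on $M$ by equivariant functors, the bar construction shows that $M\otimes_AX$ is presented by $M$ for every $A$-module $X$.

\section{Uniform objects}

\subsection{An operator on $D(\Gr)$}

Choose a nonzero dominant element of the coroot lattice. Let $Z\subset\Gr$ be the closure of the corresponding $G[[t]]$-orbit. It is an irreducible projective variety of dimension $d>0$ containing the base point. Let $\omega\in\Sph$ be its dualizing complex, and let
\[
u:\delta\longrightarrow\omega
\]
be the map given by the base point. For $c\in D(\Gr)$, convolution with $u^{\star m}$ gives a natural map $u^m_c:c\to c\star\omega^{\star m}$.

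\begin{lemma}\label{ghost}
\begin{enumerate}
\item The object $\omega$ is coherent and lies in degrees $[-d,-1]$.
\item For every $m$, the map $u^{\star m}:\delta\to\omega^{\star m}$ is nonzero in $D(\Gr)$.
\item Let $M$ be normalized, $X$ a dg-category, and $M\otimes X\to D(\Gr)$ an equivariant functor. Then $u_c=0$ for every $c$ in its essential image.
\end{enumerate}
\end{lemma}

\begin{proof}
The $!$-restriction of $\omega$ to an orbit of dimension $e$ lies in degree $-e\geq-d$, which gives the lower bound in (1). For the upper bound, we show that the constant sheaf on $Z$ lies in degrees $\geq1$. Its $!$-restriction to an orbit of dimension $e$ lies in degrees $\geq e$. The only orbit with $e=0$ is the base point. There the degree $0$ part vanishes, because the base point is not isolated in $Z$.

On de Rham cohomology, $u^{\star m}$ is the class of a point in the homology of the $m$-fold twisted product of $Z$. This proves (2).

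For (3), put $\cW_M=\Hom_{G((t))}(M,D(\Gr))\cong\Rep(\check G)$. The given functor factors through the evaluation $M\otimes\cW_M\to D(\Gr)$, which commutes with the action of $\Sph$. So it suffices to show that $u$ induces the zero natural transformation from the identity of $\cW_M$ to $-\star\omega$. Since $\cW_M$ is a direct sum of copies of $\Vect$, we can check this on each irreducible $V_\lambda$. By (1), $V_\lambda\star\omega$ lies in degrees $\leq-1$. By semisimplicity, it receives no nonzero map from $V_\lambda$.
\end{proof}

\subsection{Statement of the obstruction}

\begin{definition}
An object $c$ of a $G((t))$-category $C$ is uniform if the following holds. For every compact $p\in C$, every map $x:p\to c$, and every equivariant functor $L:C\to D(\Gr)$, there is an $m$ such that the composite
\[
L(p)\xrightarrow{L(x)}L(c)\xrightarrow{u^m}L(c)\star\omega^{\star m}
\]
is zero.
\end{definition}

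We do not require $L$ to preserve compact objects. For example, $L$ may be an infinite direct sum, and then a single $m$ must work for all the summands. A retract of a uniform object is uniform.

\begin{theorem}\label{uniform}
Let $J$ be presented by a normalized category, and let $\epsilon:J\to C$ be an equivariant functor. Then every object in the essential image of $\epsilon$ is uniform.
\end{theorem}

The theorem concerns the essential image itself. As we will see, the conclusion can fail on the subcategory which that image generates.

\subsection{Proof of Theorem \ref{uniform}}

\begin{proof}
Write $J=\colim(M\otimes X_i)$ with $M$ normalized, and fix $p$ and $L$. Define two functors from $C$ to $\Vect$ by
\[
\Psi(c)=\Hom(p,c),\qquad
\Phi(c)=\colim_m\Hom\big(L(p),L(c)\star\omega^{\star m}\big).
\]
The transition maps in the colimit are induced by $u_{L(c)}\star\omega^{\star m}$. The functor $\Psi$ is continuous because $p$ is compact. The functor $\Phi$ is exact and accessible, but need not be continuous. Applying $L$ and mapping to the colimit gives a natural transformation $\theta:\Psi\to\Phi$.

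Suppose that $c$ is the image of an object of some $M\otimes X_i$. Then $u_{L(c)}=0$ by Lemma \ref{ghost}(3). All the transition maps therefore vanish, and $\Phi(c)=0$. By Lemma \ref{appendixlemma}, the restriction of $\theta$ to $J$ is null.

Now let $c$ be in the essential image of $\epsilon$, and let $x\in H^0\Psi(c)$. Then $\theta(x)=0$ in $H^0\Phi(c)$. So $x$ dies at some finite stage $m$ of the colimit, which is the assertion.
\end{proof}

\section{The counterexample}

\subsection{Statement of results}

\begin{theorem}\label{main}
There is a compactly generated, tempered $G((t))$-category $C$ of depth $0$ which is not presented by any normalized category. In particular, $C$ is not of the form $\Whit\otimes_AX$ for any monoidal category $A$ acting on $\Whit$ and any $A$-module $X$.
\end{theorem}

\begin{corollary}\label{noequivalence}
Let $A$ be any monoidal dg-category, for instance $\QCoh(\LocSys)$. There is no equivalence of categories enriched in dg-categories
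\[
\mathbb L:G((t))\rep^{\temp}\longrightarrow A\modd
\]
such that $\mathbb L(D(\Gr)^{\temp})\cong\Rep(\check G)$ as dg-categories, with $\IC_\lambda$ acting by tensoring with $V_\lambda$. In particular, there is no such equivalence whose underlying dg-category valued functor is $\Whit(-)$.
\end{corollary}

\begin{proof}
Suppose that $\mathbb L$ exists, and let $M$ correspond to the free module $A$. Since $M$ is tempered, Lemma \ref{formal}(1) gives
\[
\Hom_{G((t))}(M,D(\Gr))=\Hom_{G((t))}(M,D(\Gr)^{\temp})\cong\mathbb L(D(\Gr)^{\temp}).
\]
Thus $M$ is normalized. Every $A$-module is a colimit of free modules $A\otimes X$. By Lemma \ref{formal}(1), colimits and tensors of tempered categories are computed in $G((t))\rep$. So every tempered category is presented by $M$, contradicting Theorem \ref{main}. The last assertion follows from (G3) and Lemma \ref{baby}.
\end{proof}

\begin{theorem}\label{regular}
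For the regular representation $C=D(G((t)))$, the functor $\epsilon_C$ is not fully faithful.
\end{theorem}

\subsection{Reduction step}

Let
\[
E=D(G((t))/I^+)^{T,w}
\]
be the category of weakly $T$-equivariant D-modules, where $T$ acts on the right. Equivalently, $E$ is the category of twisted D-modules on $\Fl$ for the universal twist parametrized by $\ft^*$. It is linear over $\Sym\ft=\mathcal O(\ft^*)$, compatibly with the action of $G((t))$. It is compactly generated by the objects induced from coherent sheaves on $\Fl$.

Let $e\in E$ be the direct image of the free module $\Sym\ft$ along the base point of $\Fl$. It is compact and corepresents the $!$-stalk at that point. It is also $I^+$-invariant and generates $E$ under the action, so $E$ has depth $0$.

There are equivariant functors
\begin{equation}\label{retract}
E\xrightarrow{\Oblv}D(G((t)))\xrightarrow{\Av}E.
\end{equation}
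The first forgets the equivariance for $I^+$ and $T$, and the second is its right adjoint. Their composite is tensoring with the regular representation $\mathcal O(T)$. It therefore contains the identity as a direct summand.

\begin{proposition}\label{algebra}
There is an algebra $\cA$ in $\End_{G((t))}(E)$ such that $\cA$ takes values in $E^{\temp}$ and the object $\cA(e)$ is not uniform.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{algebra}]
Let $C$ be the category of $\cA$-modules in $E$. It is a $G((t))$-category, and the free and forgetful functors are equivariant. The forgetful functor is continuous and conservative. So the free functor preserves compact objects and has generating image. Hence $C$ is compactly generated and has depth $0$.

Let $c\in C$ have underlying object $\underline c\in E$. The bar resolution writes $c$ as a colimit of the free modules on $\cA^j(\underline c)$ for $j\geq0$. In particular, $\underline c$ is a colimit of the objects $\cA^{j+1}(\underline c)$, so it is tempered. All the $\cA^j(\underline c)$ are thus tempered, and so are the free modules on them. This shows that $C$ is tempered.

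The object $\cA(e)$ is in the essential image of the forgetful functor $C\to E$, and it is not uniform. By Theorem \ref{uniform}, $C$ is not presented by a normalized category.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}, assuming Proposition \ref{algebra}]
Suppose that $\epsilon=\epsilon_{D(G((t)))}$ is fully faithful. Then the tempered object $\Oblv\cA(e)$ is in its essential image. The source of $\epsilon$ is presented by $\Whit$. Applying Theorem \ref{uniform} to $\Av\circ\,\epsilon$, we see that $\Av\Oblv\cA(e)$ is uniform. So is its direct summand $\cA(e)$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{algebra}}

\subsubsection{Tempered approximations to the unit}

\begin{lemma}\label{approx}
There are coherent objects $\cS_n\in\Sph$, for $n\geq1$, which are tempered in $D(\Gr)$ and such that $u^m_{\cS_n}$ is nonzero in $D(\Gr)$ whenever $n>md$.
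\end{lemma}

\begin{proof}
Put $\Xi=\Av_*^{G[[t]]}\cF_0$. It is bounded and holonomic with finite-dimensional support, hence coherent. It is tempered by Lemma \ref{formal}(3). By (G3),
\[
\Hom_{\Sph}(\IC_\lambda,\Xi)=\Hom_{\cW}(\cF_0\star\IC_\lambda,\cF_0).
\]
This complex is $k$ for $\lambda=0$ and vanishes otherwise. The lowest cohomology object of $\Xi$ has a simple subobject, so it must sit in degree $0$. The unit map $\delta\to\Xi$ is nonzero, and so it is injective on $H^0$. Its fiber $Q$ therefore lies in degrees $\geq1$.

Let $\cS_n$ be the cone of the map $Q^{\star n}\to\delta$. It is an iterated extension of the objects $Q^{\star j}\star\Xi$ for $0\leq j<n$. These lie in the subrepresentation generated by $\Xi$, because the equivariant functor $-\star\Xi$ takes the generator $\delta$ to $\Xi$. Hence $\cS_n$ is tempered.

The composite of $\delta\to\cS_n$ with $u^m_{\cS_n}$ equals
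\[
\delta\xrightarrow{u^{\star m}}\omega^{\star m}\longrightarrow\cS_n\star\omega^{\star m}.
\]
The first map is nonzero by Lemma \ref{ghost}(2). The fiber of the second is $Q^{\star n}\star\omega^{\star m}$. By (G1) and Lemma \ref{ghost}(1), this fiber lies in degrees $\geq n-md$. If $n>md$, it receives no nonzero map from $\delta$. The composite is then nonzero.
\end{proof}

\subsubsection{Generic twists}

Make $k[s]$ a $\Sym\ft$-algebra by means of the line $s\mapsto2s\rho$ in $\ft^*$, and put $\KK=k(s)$. Let $E_{\KK}$ be the category of $\KK$-modules in $E$. It is the category of $2s\rho$-twisted D-modules on the base change of $\Fl$ to $\KK$. The forgetful functor $E_{\KK}\to E$ is equivariant, and $E_{\KK}$ has depth $0$.

\begin{lemma}\label{generic}
The category $E_{\KK}$ is tempered.
\end{lemma}

\begin{proof}
Let $I'\subset P_{\check\rho}$ be the preimage of $B^-$. This is an Iwahori subgroup containing $T$. Choose $x\in\Fl(k)$ with stabilizer $I'$. Since $G((t))$ acts transitively on $\Fl$, the skyscraper $\delta_x\in E_{\KK}$ generates $E_{\KK}$ under the action. It suffices to show that $\delta_x$ is tempered.

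The orbit $P_{\check\rho}\cdot x$ is a closed copy of $G/B^-$, and $\Io\cdot x\cong N$ is its big cell. This cell carries an $(\Io,\psi)$-equivariant twisted local system of rank one. Let $\cF$ be its $*$-extension. Let $\cF'$ be the $*$-average of $\cF$ with respect to the prounipotent radical of $I'$. By Lemma \ref{formal}(3), $\cF'$ is tempered. Since $x$ is fixed by $I'$, the $!$-stalks of $\cF'$ and $\cF$ at $x$ agree, and so they are nonzero.

The $I'$-orbits on $G/B^-$ are indexed by $v\in W$, with $v=1$ corresponding to $x$. They give a finite filtration of $\cF'$ with graded pieces $\nabla_v\otimes_{\KK}U_v$. Here $\nabla_v$ is the $*$-extension of the rank one equivariant twisted local system on the orbit, and $U_v$ is a complex of $\KK$-vector spaces. The filtration begins with $\delta_x\otimes U_1$, and $U_1\neq0$.

The object $\nabla_v$ is $T$-equivariant against a multiplicative local system $\mathcal K_v$ on $T_{\KK}$. Up to a common sign, the residues of the $\mathcal K_v$ are the $|W|$ distinct Weyl translates of $2s\rho$. For $v\neq1$, the residue of $\mathcal K_v^{-1}\otimes\mathcal K_1$ is therefore $s$ times a nonzero weight. This residue is not integral, so $H^*(T_{\KK},\mathcal K_v^{-1}\otimes\mathcal K_1)=0$. It follows that the $(T,\mathcal K_v)$-average of $\delta_x\otimes U_1$ vanishes, and so
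\[
\Hom(\nabla_v\otimes U_v,\delta_x\otimes U_1)=0\qquad(v\neq1).
\]
Thus $\delta_x\otimes U_1$ is a direct summand of $\cF'$. A shift of $\delta_x$ is a direct summand of that, so $\delta_x$ is tempered.
\end{proof}

\subsubsection{Integral twists}

For $n\geq1$, the fiber of $E$ at $2n\rho\in\ft^*$ is the category of D-modules on $\Fl$ twisted by a $G((t))$-equivariant line bundle. Tensoring with that line bundle identifies it with $D(\Fl)$, equivariantly. Let $\pi:\Fl\to\Gr$ be the projection, which is proper. We obtain adjoint pairs of continuous equivariant functors
\[
i_n^*:E\rightleftarrows D(\Fl):i_{n,*},\qquad
\pi_*:D(\Fl)\rightleftarrows D(\Gr):\pi^!.
\]
They satisfy $\pi_*i_n^*(e)\cong\delta$. Define
\[
L_n:E\longrightarrow D(\Gr),\qquad L_n(c)=(\pi_*i_n^*c)\star\cS_n.
\]
By (G2), $L_n$ has the continuous equivariant right adjoint $R_n(c)=i_{n,*}\pi^!(c\star\cS_n^\vee)$. So $\cA_n=R_nL_n$ is an algebra in the presentable monoidal category $\End_{G((t))}(E)$. We set
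\[
\cA=\prod_{n\geq1}\cA_n,
\]
where the product is taken in this category.

\subsubsection{The values of $\cA$ are tempered}

The functor $-\star\cS_n$ takes the generator $\delta$ to a tempered object. So $L_n$ takes values in $D(\Gr)^{\temp}$, and $\cA_n$ takes values in $E^{\temp}$. The same then holds for $\bigoplus_n\cA_n$. It remains to treat the cone $\cA_\infty$ of the map $\bigoplus_n\cA_n\to\cA$.

The category $\End_{G((t))}(E)$ is $\Sym\ft$-linear through the target. Since $\cA_n$ factors through $i_{n,*}$, it is a module over the $\Sym\ft$-algebra $k[s]$, with $s$ acting by $n$. The forgetful functor from $k[s]$-modules preserves sums and products. Hence $\cA_\infty$ is also a $k[s]$-module.

For $a\in k$, the element $s-a$ acts invertibly on all but at most one of the $\cA_n$. It therefore acts invertibly on $\cA_\infty$. So $\cA_\infty$ is a $\KK$-module, and it takes values in the image of $E_{\KK}$. By Lemma \ref{generic}, these values are tempered.

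\subsubsection{The object $\cA(e)$ is not uniform}

Let $x:e\to\cA(e)$ be the unit, and put $L=\bigoplus_nL_n$. Suppose that $u^m\circ L(x)=0$ for some $m$. Then $u^m\circ L_n(x)=0$ for every $n$.

The map $L_n(x)$ has a retraction, namely the composite
\[
L_n\cA(e)\longrightarrow L_nR_nL_n(e)\longrightarrow L_n(e)
\]
of the projection and the counit. By naturality of $u^m$, it follows that $u^m$ vanishes on $L_n(e)\cong\cS_n$ for every $n$. This contradicts Lemma \ref{approx} for $n>md$. The proof of Proposition \ref{algebra} is complete.\qed

\subsection{Remarks}

\subsubsection{What is ruled out}

Raskin \cite{Ras15} compares two meanings of ``category over $\LocSys$'': modules over $\QCoh(\LocSys)$, and sheaves of categories. We do not use that comparison. Corollary \ref{noequivalence} rules out the first meaning.

More generally, let $C$ be as in Theorem \ref{main}. Then $\epsilon_C$ is a functor between tempered categories which is an equivalence on Whittaker models but is not an equivalence. This rules out any spectral description in which the Whittaker model corresponds to a functor that reflects equivalences.

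The hypothesis on $G$ is necessary. For a torus, every category is tempered, and the correspondence follows from geometric class field theory \cite[\S 1]{Ras15}.

\subsubsection{What is not ruled out}

Our results do not contradict the conjectural equivalence $\cB\cong\QCoh(\LocSys)$, or the conjectural action of $\QCoh(\LocSys)$ on every $G((t))$-category. They show that this structure on the Whittaker model cannot classify tempered categories.

The construction needs an algebraic family containing infinitely many integral twists. It says nothing against the Betti theory of \cite{DT}, or the theory with restricted variation, for which see \cite{Bog}. We do not prove a corrected form of \eqref{expected}.

\section{Supplements}

\subsection{Tempered and anti-tempered objects}

We now turn to the second functor in \eqref{three}. It is an equivalence on Whittaker models, because $\Whit(-)$ preserves quotients.

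\begin{theorem}\label{orthogonality}
Let $C=D(G((t)))$. There is a nonzero morphism between objects of $C^{\temp}$ which factors through an object of $C^{\at}$. In particular, the functor $C^{\temp}\to C/C^{\at}$ is not faithful. Moreover, neither of $C^{\temp}$ and $C^{\at}$ is left orthogonal to the other.
\end{theorem}

\begin{proof}
The functor $\Oblv$ of \eqref{retract} is faithful, since the identity is a summand of $\Av\circ\Oblv$. By Lemma \ref{formal}, it takes $E^{\temp}$ to $C^{\temp}$ and $E^{\at}$ to $C^{\at}$. So it suffices to find such a morphism in $E$.

We first work in $D(\Gr)$, with the objects $\Xi$ and $Q$ from the proof of Lemma \ref{approx}. Dualizing gives a triangle $\Xi^\vee\to\delta\to Q^\vee$, with $Q^\vee$ in degrees $\leq-1$. The object $\Xi^\vee$ is tempered, being a retract of $\Xi^\vee\star\Xi\star\Xi^\vee$. Put $\delta'=\colim_m(Q^\vee)^{\star m}$, and complete the natural map to a triangle
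\[
\delta''\longrightarrow\delta\longrightarrow\delta'\xrightarrow{\ \partial\ }\delta''[1].
\]
The object $\delta''$ is a colimit of finite extensions of the objects $(Q^\vee)^{\star j}\star\Xi^\vee$, so it is tempered. By (G1) and (G3), $\cF_0\star\IC_\lambda\star(Q^\vee)^{\star m}$ lies in degrees $\leq-m$ of $\Rep(\check G)$. Passing to the colimit, we see that $-\star\delta'$ kills $\cW$. By Lemmas \ref{baby} and \ref{formal}(2), $\delta'$ lies in $D(\Gr)^{\at}$.

We claim that $\partial$ is nonzero on the $!$-stalk at some $k$-point of $\Gr$. Otherwise $\delta\to\delta'$ is surjective on the cohomology of every $!$-stalk. Since $\delta'$ is $G[[t]]$-equivariant, this forces $\delta'=0$ or $\delta'\cong\delta$. The second is impossible because $\cF_0\star\delta'=0$. The first would make $D(\Gr)$ tempered. But de Rham cohomology is a nonzero equivariant functor $D(\Gr)\to\Vect$, and $\Whit(\Vect)=0$. This proves the claim. Choose $g\in G((t))(k)$ representing such a point.

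For $c\in D(\Gr)$, put $\Sigma(c)=\bigoplus_{n\geq1}i_{n,*}\pi^!c\in E$, and write $c_g$ for the $!$-stalk of $c$ at $g$. The object $p=(g\cdot e)\otimes_{\Sym\ft}\KK$ is tempered by Lemma \ref{generic}. Let $k_n$ be the residue field of $\ft^*$ at $2n\rho$. Then
\[
\Hom_E(p,\Sigma(c))=H(c_g),\qquad\text{where}\quad
H(U)=\Hom_{\Sym\ft}\Big(\KK,\bigoplus_nk_n\otimes U\Big).
\]
We have $\Hom_{\Sym\ft}(\KK,\prod_nk_n)=0$, while $\prod_nk_n/\bigoplus_nk_n$ is a nonzero $\KK$-vector space. So $H(k)\neq0$. Every nonzero map in $\Vect$ has the identity of a shift of $k$ as a retract. Hence $H(\partial_g)$ is nonzero on cohomology.

Thus there are an integer $j$ and a map $p[j]\to\Sigma(\delta')$ such that the composite
\[
p[j]\longrightarrow\Sigma(\delta')\xrightarrow{\Sigma(\partial)}\Sigma(\delta'')[1]
\]
is nonzero. The outer terms are tempered, and the middle term lies in $E^{\at}$.
\end{proof}

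\subsection{Compact open subgroups}

Finally, we answer the question in \cite[Remark 2.3]{Yang}. Lemma 2.2 of that paper does not extend to all compact open subgroups, and even its full faithfulness assertion fails.

\begin{corollary}
Let $G=GL_r$ with $r\geq2$. There is a prounipotent subgroup $K\subset G[[t]]$ of finite codimension such that the convolution functor
\[
D(G((t))/K)\otimes_{D(K\backslash G((t))/K)}D(K\backslash G((t)))\longrightarrow D(G((t)))
\]
is not fully faithful.
\end{corollary}

\begin{proof}
Define a homomorphism $\chi:G((t))\to\mathbb G_a$ by $\chi(g)=\operatorname{Res}(t^{-1}\,d\log\det g)$. Let $K\subset\Io$ be the kernel of $\psi-\chi$. It is conjugate to a subgroup of finite codimension in $G[[t]]$, so it suffices to treat this $K$.

Tensoring with the exponential D-module of $\chi$ is a monoidal autoequivalence of $D(G((t)))$. Since $\chi=\psi$ on $K$, it identifies the functor in question with the evaluation functor
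\[
\epsilon:M\otimes_{\End(M)}\Hom_{G((t))}\big(M,D(G((t)))\big)\longrightarrow D(G((t))),
\]
where $M=D(G((t)))_{K,\psi}$.

Let $Z_1\subset\Io$ be the group of scalar matrices with entries in $1+tk[[t]]$. The character $\psi$ is trivial on $Z_1$ and $\chi$ is not, so $\Io=K\cdot Z_1$. As $Z_1$ acts trivially on $\Gr$, we get $D(\Gr)^{K,\psi}=\cW$. Hence $M$ is normalized.

By Lemma \ref{formal}(3), $\Oblv\cA(e)$ lies in the subrepresentation generated by $(\Io,\psi)$-invariant objects. These objects are also $(K,\psi)$-invariant. If $\epsilon$ were fully faithful, its essential image would therefore contain $\Oblv\cA(e)$. This gives the same contradiction as in the proof of Theorem \ref{regular}.
\end{proof}

\appendix

\section{Appendix}

We record the formal fact about colimits used in the proof of Theorem \ref{uniform}.

\begin{lemma}\label{appendixlemma}
Let $J=\colim J_i$ be a colimit of dg-categories. Let $\Psi:J\to\Vect$ be continuous, and let $\Phi:J\to\Vect$ be exact and accessible. If $\Phi$ vanishes on the image of every $J_i$, then every natural transformation $\Psi\to\Phi$ is null.
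\end{lemma}

\begin{proof}
Let $\mathcal D$ be the category of triples $(c,U,\alpha)$ with $c\in J$, $U\in\Vect$ and $\alpha:U\to\Phi(c)$. It is accessible because $\Phi$ is. The colimit of a diagram $(c_j,U_j,\alpha_j)$ is given by $\colim c_j$ and $\colim U_j$, with the structure map
\[
\colim U_j\longrightarrow\colim\Phi(c_j)\longrightarrow\Phi(\colim c_j).
\]
So $\mathcal D$ is presentable, and the projection $\mathcal D\to J\times\Vect$ preserves and reflects colimits.

Natural transformations $\Psi\to\Phi$ are the same as lifts of the functor $(\operatorname{id},\Psi):J\to J\times\Vect$ to $\mathcal D$. By the previous paragraph, every such lift preserves colimits. The same applies after restricting to each $J_i$.

Colimits of dg-categories are computed in presentable categories. So the space of lifts for $J$ is the limit of the spaces of lifts for the $J_i$. Each of the latter is a space of natural transformations to the zero functor, and is therefore contractible. The space of natural transformations $\Psi\to\Phi$ is thus contractible as well.
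\end{proof}

\end{document}
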